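# Strong asymptotic freeness of Haar unitaries in tensor representations of almost linear order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bordenave and Collins proved that independent Haar unitary matrices of size $n$ remain strongly asymptotically free in tensor representations of order $q\le c\ln n/\ln\ln n$, once the invariant vectors are removed. The range has since been extended to $q\le n^{1/3-\delta}$. We prove the result, uniformly, for $q\le n/(\ln n)^{O(1)}$. This is optimal up to the logarithmic factor, because the statement fails for $q=n$. As a consequence, strong asymptotic freeness holds simultaneously in all nontrivial irreducible representations of $\mathrm{SU}_n$ of dimension at most $\exp(n/(\ln n)^{O(1)})$. The proof has four ingredients: (i) differential operators that imitate the cylinder sets of the boundary of the free group, (ii) a restricted isometry property for words in Haar unitaries, (iii) counting estimates for non-commuting spectral projections, and (iv) an approximate joint measurement of position and momentum on the unitary group.

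## 1 Introduction

Independent Haar unitary matrices of large size behave like the generators of a free group in its regular representation. Voiculescu [21] established this for normalized traces. The corresponding statement for operator norms, known as strong asymptotic freeness, is due to Collins and Male [11], following the work of Haagerup and Thorbjørnsen [13] on Gaussian matrices.

Bordenave and Collins [4] asked what happens when the matrices are first sent through a representation of $\mathbb U_n$. They proved strong asymptotic freeness for $\bar U^{\otimes q_-}\otimes U^{\otimes q_+}$, away from the invariant vectors, when $q=q_-+q_+\le c\ln n/\ln\ln n$. Using the polynomial method of [9], Magee and de la Salle [17] reached $q\le n^{1/42-\delta}$. Chen, Garza-Vargas and van Handel [10] then obtained $q\le n^{1/3-\delta}$, which is the best range we know of. For the symmetric group, see Cassidy [8].

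In the other direction, the tensor power of order $n$ contains the determinant, which has dimension one. This leaves a question: *does strong asymptotic freeness persist until $q$ is nearly $n$?* Theorem 1 shows that it does, up to a power of $\ln n$. We treat only the unitary and special unitary groups, and we have not tried to optimize that power.

The usual tools already meet an obstacle at $q=\sqrt n$. The a priori Lipschitz constant of the norm, as a function of the unitaries, is of order $q$, so concentration of measure works at speed $n/q^2$. A trace method needs words whose length is at least the logarithm of the dimension. It therefore integrates products of at least about $q^2$ matrix entries, whereas the stable Weingarten formulas apply to about $n$ entries.

We instead regard the random matrix as a multiplication operator on a space of functions of the unitaries, and study it on functions of small Dirichlet energy. Related operator viewpoints appear in the path-recording oracle of Ma and Huang [16] and in recent work on matrix concentration [3].

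Several other ideas are borrowed. Proposition 5 adapts the standard proof that the free group acts amenably on its boundary [6], and Lemma 7 follows the proof of Haagerup's inequality [12]. Lemma 9 uses Pisier's Möbius inversion argument [19]. The joint measurement in Section 6 is modelled on that of Arthurs and Kelly [2], and our use of banded operators is in the spirit of [1]. The polynomial filter in Section 7 is the device by which Brooks and Lindenstrauss [5] delocalize eigenvectors of regular graphs.

Section 2 gives the statements and the plan of the proof. Sections 3 to 6 develop the four ingredients, and Section 7 assembles them.

## 2 Strong asymptotic freeness for tensors of almost linear order

### 2.1 Main result

Fix $d\ge2$, and let $U=(U_1,\dots,U_d)$ be independent Haar elements of $\mathbb U_n$. Let $\mathbb F_d$ be the free group on $g_1,\dots,g_d$ and $\lambda$ its left regular representation. For $w\in\mathbb F_d$, the matrix $w(U)$ is obtained by substituting $U_i$ for $g_i$.

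The irreducible representations $(\pi_\rho,V_\rho)$ of $\mathbb U_n$ are indexed by non-increasing vectors $\rho\in\mathbb Z^n$. We set $|\rho|=\sum_i|\rho_i|$, the total number of boxes in the two Young diagrams of the signature. To a polynomial $P=\sum_w a_w\otimes w\in M_r(\mathbb C)\otimes\mathbb C[\mathbb F_d]$ we associate
$$P_\rho=\sum_w a_w\otimes\pi_\rho(w(U)),\qquad P_\star=\sum_w a_w\otimes\lambda(w).$$
Finally, set $q_n=n/(\ln n)^{1001}$.

**Theorem 1.** *For every $P$ and every $\varepsilon>0$, for all $n$ large enough,*
$$\mathbb P\Big(\max_{1\le|\rho|\le q_n}\|P_\rho\|>\|P_\star\|+\varepsilon\Big)\le e^{-q_n}.$$
*Moreover, with probability one, for every $r$ and every $P$,*
$$\lim_{n\to\infty}\ \max_{1\le|\rho|\le q_n}\big|\,\|P_\rho\|-\|P_\star\|\,\big|=0 .$$

In a tensor representation of order $q$, the orthogonal complement of the invariant vectors is a direct sum of spaces $V_\rho$ with $1\le|\rho|\le q$. We thus obtain the following extension of the main theorem of [4].

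**Corollary 2.** *Let $P_{q_-,q_+}$ be the value of $P$ at the matrices $\bar U_i^{\otimes q_-}\otimes U_i^{\otimes q_+}$, restricted to the orthogonal complement of the $\mathbb U_n$-invariant vectors. With probability one, $\|P_{q_-,q_+}\|\to\|P_\star\|$ uniformly over $1\le q_-+q_+\le q_n$.*

This fails for $(q_-,q_+)=(0,n)$. Indeed, if $P$ is the sum of three elements of a free basis of the commutator subgroup, the determinant gives the value $3>\|P_\star\|$.

**Corollary 3.** *Let $U_1',\dots,U_d'$ be independent Haar elements of $\mathrm{SU}_n$. With probability one, $\|\sum_w a_w\otimes\pi(w(U'))\|\to\|P_\star\|$ uniformly over the nontrivial irreducible representations $\pi$ with $\dim\pi\le\exp(n/(\ln n)^{1002})$.*

*Proof.* By [17, Section 2.2], $\pi$ is the restriction of some $\pi_\rho$ with $\dim\pi\ge\exp(c\min(|\rho|,n))$, where $c>0$ is universal. Hence $1\le|\rho|\le q_n$. Multiplying the $U_i'$ by independent uniform phases gives Haar elements $U_i$ of $\mathbb U_n$. The matrix in the statement equals $P^\theta_\rho$, where $P^\theta=\sum_w\theta(w)a_w\otimes w$ for some character $\theta$ of $\mathbb F_d$. We have $\|P^\theta_\star\|=\|P_\star\|$. The convergence in Theorem 1 is uniform in $\theta$, by equicontinuity on the compact torus of characters. ∎

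### 2.2 Overview of the proof

The free group acts on $V_\rho$-valued functions of $U$ by $(\Pi(w)f)(U)=\pi_\rho(w(U))f(U)$. If $P_\rho$ has an outlier with non-negligible probability, the function $e^{\beta P_\rho}$ is mostly carried by the outliers, and its Dirichlet energy is small.

In Section 3 we attach a first-order differential operator $D_s$ to each letter $s$. These operators satisfy the linear relations of the indicators of the sets of words beginning with $s$. If they were also nonnegative, they would force $\|\Pi(P)f\|\le(\|P_\star\|+o(1))\|f\|$. For small $q$, the energy bound makes them nearly nonnegative. For large $q$ it does not.

We prove a substitute, Theorem 15. Among the superpolynomially many translates $\Pi(x)f$ with $|x|\lesssim(\ln n)^2$, the total mass on which $D_s$ is significantly negative is polynomial in $n$. A function carried by outliers is close to a combination of its own translates whose coefficients have superpolynomially small $\ell^2$ norm. It therefore does not see the negative part of $D_s$, which gives a contradiction.

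To prove Theorem 15, we replace the derivatives in $D_s$ by a classical random matrix (Section 6). We then count (Section 5), using the restricted isometry property of Section 4.

### 2.3 Conventions and standard tools

Throughout, $n$ is large and
$$\ell=\lceil\ln n\rceil,\qquad R=\ell^2,\qquad Q=\lfloor n\ell^{-1000}\rfloor\ge q_n .$$
The constants $c>0$ and those in $O(\cdot)$ depend only on $d$, and in Section 7.3 also on $P$ and $\varepsilon$.

The *letters* are the $g_i^{\pm1}$, and $U_s=s(U)$. When $U$ is understood, we write $w$ for $w(U)$. The ball of radius $R$ in $\mathbb F_d$ is $\mathbb B_R$; it has $e^{O(\ell^2)}$ elements. We write $|\cdot|_2$ for Euclidean and Hilbert–Schmidt norms, and $\mathbf 1\{A\in I\}$ for spectral projections.

Equip $\mathbb U_n^d$ with the Riemannian metric given by the Hilbert–Schmidt norm. By [18], its Haar measure satisfies
$$\operatorname{Ent}(F^2)\le O(1/n)\,\mathbf E|\nabla F|^2. \tag{1}$$
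By Herbst's argument, every $K$-Lipschitz function $F$ then satisfies
$$\mathbf E\exp\big(cn(F-\mathbf EF)^2/K^2\big)\le2. \tag{2}$$

We also need polynomial cutoffs. For $0\le a<b\le1$, the polynomial $h(t)=\mathbb P(\mathrm{Bin}(m,t)\ge m(a+b)/2)$ has degree at most $m$ and maps $[0,1]$ into itself. By Hoeffding's inequality,
$$h\le e^{-m(b-a)^2/2}\ \text{ on }[0,a],\qquad 1-h\le e^{-m(b-a)^2/2}\ \text{ on }[b,1]. \tag{3}$$

## 3 Casimir operators and the boundary of the free group

This section introduces the operators $D_s$ and shows that their positivity bounds norms.

### 3.1 The boundary operators

Let $(H_a)_{a\le n^2}$ be an orthonormal basis of the Hermitian matrices. Then $\sum_aH_aMH_a=\operatorname{Tr}(M)1$, and $\sum_aH_a\otimes H_a$ is the flip. For a representation $\pi$, let $d\pi$ be the complex linear map such that $\pi(e^{iH})=e^{i\,d\pi(H)}$. The Casimir operator $\sum_ad\pi(H_a)^2$ acts on $V_\nu$ as the scalar $C(\nu)=\sum_i\nu_i(\nu_i+n+1-2i)$. From this formula,
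$$|\nu|_2^2\le C(\nu),\qquad \big|C(\nu)-n|\nu|\big|\le|\nu|^2,\qquad |C(\nu)-C(\nu')|\le|\nu-\nu'|\,(|\nu|_\infty+|\nu'|_\infty+n). \tag{4}$$
By highest weight theory [15], if $V_{\nu'}\subset V_\nu\otimes V_\rho$, then $\nu'-\nu$ is a weight of $V_\rho$ and
$$|\nu'-\nu|\le|\rho|,\qquad C(\nu')\le C(\nu+\rho)=C(\nu)+C(\rho)+2\langle\nu,\rho\rangle\le\big(\sqrt{C(\nu)}+\sqrt{C(\rho)}\big)^2. \tag{5}$$

Fix $\rho$ with $1\le q=|\rho|\le Q$, and set
$$C=C(\rho)=(1+o(1))nq,\qquad E=nqQ\ell^7 .$$
Embed $V_\rho$ in $\mathcal V=(\mathbb C^n)^{\otimes q_+}\otimes(\overline{\mathbb C^n})^{\otimes q_-}$, where $q_++q_-=q$. Let $\pi$ be the representation on $\mathcal V$, and let $\pi^+,\pi^-$ be the actions on the two groups of factors. Put $J_a^\pm=d\pi^\pm(H_a)$ and $J_a=J_a^++J_a^-$. The operator $\mathcal C=\sum_aJ_a^2$ is at most $2nq$, and equals $C$ on $V_\rho$.

Let $\mathcal H=L^2(\mathbb U_n^d;\mathcal V\otimes\mathcal K)$, where $\mathcal K$ is an auxiliary finite-dimensional Hilbert space. Let $\Pi(w)$ be multiplication by $\pi(w(U))$. For a letter $s$ and a Hermitian $H$, define
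$$L_s(H)f=-i\frac{d}{dt}\Big|_{t=0}f(\text{$U$ with $U_s$ replaced by $e^{itH}U_s$}),\qquad L_{s,a}=L_s(H_a).$$
Identities between unbounded operators are understood on polynomials in the entries of the $U_i$ and $\bar U_i$.

The operators $-L_{s,a}$ generate a unitary action of $\mathbb U_n$, with Casimir operator $\Delta_s=\Delta_{s^{-1}}$. Let $\Delta=\sum_{i\le d}\Delta_{g_i}$ be the Laplacian, and let $\mathcal H_{E'}$ be the finite-dimensional range of $\mathbf 1\{\Delta\le E'\}$. On $\mathcal H_{E'}$, the highest weights of the action $-L_s$ satisfy $|\nu|_2\le\sqrt{E'}$. By (5), multiplication by $\pi(U_s)$ or $\pi^-(U_s)$ raises $\sqrt\Delta$ by at most $\sqrt{2nq}$, and multiplication by an entry of $U_s$ raises it by at most $\sqrt n$. In particular, $\Pi(x)\mathcal H_E\subset\mathcal H_{4E}$ for $x\in\mathbb B_R$.

Our basic operators are
$$A_s=\sum_aJ_aL_{s,a}=\tfrac12\Big(\mathcal C+\Delta_s-\sum_a(J_a-L_{s,a})^2\Big),\qquad D_s=A_s/C. \tag{6}$$
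The three Casimir operators in (6) commute with each other and with $\Delta$.

Functions with values in $\operatorname{End}(\mathbb C^r\otimes V_\rho)$, with the Hilbert–Schmidt norm and with operators acting by left multiplication, are a special case of $V_\rho\otimes\mathcal K$-valued functions. Such a function is *equivariant* if $f(gUg^*)=\pi(g)f(U)\pi(g)^*$ for all $g\in\mathbb U_n$. Equivariance is preserved by $\Delta$, by $D_s$ and by $\Pi(P)=\sum_wa_w\otimes\Pi(w)$.

**Lemma 4.** *The following hold on $V_\rho\otimes\mathcal K$-valued functions.*

*(i) $D_s\Pi(s)=\Pi(s)(1-D_{s^{-1}})$.*

*(ii) On equivariant functions, $\sum_sD_s\le1+q^2/C$.*

*(iii) On $\mathcal H_{E'}$, we have $D_s\ge-q\sqrt{E'}/C$ and $\|D_s\|\le\sqrt{E'/C}$.*

*(iv) If $V_\rho=\mathbb C^n$, the eigenvalues of $A_s$ on the $\nu$-isotypic component of the action $-L_s$ are the numbers $i-1-\nu_i$ for which $\nu+e_i$ is non-increasing.*

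*Proof.* (i) We have $L_{s,a}\Pi(s)=\Pi(s)L_{s,a}+J_a\Pi(s)$. At each point $U$, we also have $L_s(U_sHU_s^*)=-L_{s^{-1}}(H)$. A change of orthonormal basis gives
$$\Pi(s)^*A_s\Pi(s)=C+\sum_ad\pi(U_s^*H_aU_s)L_{s,a}=C-A_{s^{-1}}.$$

(ii) Differentiating the equivariance relation gives $\sum_sL_{s,a}f=[J_a,f]$. Hence
$$\sum_sA_sf=Cf-\sum_aJ_afJ_a=\tfrac12\sum_a[J_a,[J_a,f]].$$
This is half the Casimir operator of $V_\rho\otimes V_\rho^*$, so it is at most $C+q^2$ by (5).

(iii) On the $\nu$-isotypic component, (5) and (6) give $A_s\ge-\langle\rho,\nu\rangle$. The norm bound is the Cauchy–Schwarz inequality.

(iv) By (6) and the Pieri rule, the eigenvalues are $\frac12(n+C(\nu)-C(\nu+e_i))$. ∎

### 3.2 Positivity implies the free bound

We write $(D)_\pm$ for the positive and negative parts of $D$.

**Proposition 5.** *Let $f=f_n$ be a bounded sequence of equivariant polynomial functions, for signatures with $1\le|\rho_n|\le Q$. Suppose that $\|(D_s)_-\Pi(x)f\|\to0$ for every letter $s$ and every fixed $x\in\mathbb F_d$. Then $\|\Pi(P)f\|\le\|P_\star\|\,\|f\|+o(1)$.*

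*Proof.* Let $D_0=1-\sum_sD_s$, so that $D_0\ge-o(1)$ by Lemma 4(ii). For $j$ a letter or $0$, set $\omega(x,j)=\|(D_j)_+^{1/2}\Pi(x)f\|^2$. This equals $\langle\Pi(x)f,D_j\Pi(x)f\rangle+o(1)$. By Lemma 4(i), up to errors $o(1)$,
$$\sum_j\omega(x,j)=\|f\|^2,\qquad \omega(x,s)+\omega(s^{-1}x,s^{-1})=\|f\|^2 .$$

View $(x,s)$ as the edge from $x$ to $s^{-1}x$ in the Cayley tree, and call it *outward* if it points away from the identity. Let $\mathsf a_i$ be the sum of $\omega$ over the outward edges with $|x|=i$, and let $\mathsf b_i=\sum_{|x|=i}\omega(x,0)$. The two relations give $\mathsf a_i=\mathsf b_{i+1}+\mathsf a_{i+1}+o(1)$. Therefore
$$\mathsf b_0+\dots+\mathsf b_i+\mathsf a_i=\|f\|^2+o(1). \tag{7}$$

Fix $k\ge1$. Put $\alpha(x,0)=(1-|x|/k)_+$. Put $\alpha(x,s)=1/k$ if $(x,s)$ is outward and $|x|<k$, and $\alpha(x,s)=0$ otherwise. Define a square-summable family by
$$(Wf)(x,j)=\sqrt{\alpha(x,j)}\,(D_j)_+^{1/2}\Pi(x)f .$$
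Averaging (7) over $0\le i<k$ gives $\|Wf\|=\|f\|+o(1)$. The same holds for $\Pi(P)f$, which also satisfies the hypothesis.

The formula $(\varrho(w)F)(x,j)=F(xw,j)$ defines a multiple of the regular representation. We have
$$\|W\Pi(w)f-\varrho(w)Wf\|^2\le\sum_{y,j}|\alpha(yw^{-1},j)-\alpha(y,j)|\,\omega(y,j)\le\frac{5|w|}k\|f\|^2+o(1).$$
To see the last inequality, note that $\alpha(yw^{-1},j)$ is the weight obtained by rooting the tree at $w$. The terms with $j=0$ contribute at most $|w|\|f\|^2/k+o(1)$, by (7). An edge whose weight changes is either one of the $2|w|$ oriented edges between the two roots, or an outward edge with $k-|w|\le|y|<k+|w|$. For the latter we use (7) again.

Since $W$ commutes with the coefficients $a_w$, we obtain
$$\|\Pi(P)f\|\le\Big(\|P_\star\|+\sum_w\|a_w\|\sqrt{5|w|/k}\Big)\|f\|+o(1).$$
It remains to let $k\to\infty$. ∎

## 4 A restricted isometry property for words

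Let $\Lambda_M(U)$ be the maximum of $\|z(U)\|$ over all $z=\sum_w\zeta_ww$ with $|\zeta|_2\le1$ that are supported on at most $M$ elements of $\mathbb B_{6R}$. We call $U$ *good* if $\Lambda_Q(U)\le\ell^5$. This is a one-sided restricted isometry property, in the sense of [7], for the orbit of every vector.

**Proposition 6.** *We have $\mathbb P(U\text{ is not good})\le\exp(-n\ell^{-15})$.*

We first bound the expectation for a single $z$.

**Lemma 7.** *If $z$ is as above with $M\le2Q$, then $\mathbf E\|z(U)\|=O(R^2)$.*

*Proof.* We apply Section 3.1 with $V_\rho=\mathbb C^n$ and $r=1$. Let $m=\ell^4$, and let $\mathcal P_m$ be the space of equivariant polynomials of degree at most $m$. The highest weights occurring there have $|\nu|\le m$. If $\nu+e_i$ is non-increasing, then $i\le m+1$ or $i>n-m$. By Lemma 4(iv), the spectrum of $D_s$ on $\mathcal P_m$ lies within $2m/n$ of $\{0,1\}$.

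Let $I_s=\mathbf 1\{D_s>1/2\}$ and $S_s=I_s\Pi(s)$. By Lemma 4(i) and (ii), on $\mathcal P_m$,
$$\Pi(s)=S_s+S_{s^{-1}}^*,\qquad\sum_sS_sS_s^*=\sum_sI_s\le1+\delta,\qquad\delta=O(m/n).$$
In particular $I_sI_tI_s\le\delta I_s$ for $s\ne t$, and so $\|I_sI_t\|\le\sqrt\delta$.

For a reduced word $u$, let $S_u$ be the corresponding product of the $S_s$. Expand $\Pi(w)$ letter by letter. The terms containing an adjacent pair $S_{s^{-1}}^*S_t=\Pi(s)I_{s^{-1}}I_t\Pi(t)$ can be grouped according to their factors up to the first such pair. There are at most $|w|^2$ groups. Each has norm at most $\sqrt\delta$ on $\mathcal P_{m/2}$, since $t\ne s^{-1}$. The remaining terms are the $S_uS_{v^{-1}}^*$, where $w=uv$ without cancellation.

Fix $|u|$ and $|v|$. The families $(S_u^*)_u$ and $(S_{v^{-1}}^*)_v$ are columns of norm at most $(1+\delta)^{3R}$ on $\mathcal P_{m-6R}$, and the matrix $(\zeta_{uv})$ has norm at most $1$. Summing over the two lengths shows that the norm of $\Pi(z)$ on $\mathcal P_{m/2}$ is at most
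$$O(R^2)+O(R^2)\sqrt{\delta}\sum_w|\zeta_w|=O(R^2),$$
because $\delta Q\le1$. The same bound holds for $z^*$. Applying $z$ and $z^*$ alternately, $\ell$ times in total, to the constant function $1$ gives $\mathbf E\operatorname{Tr}(z^*z)^\ell\le n\,O(R^2)^{2\ell}$. ∎

*Proof of Proposition 6.* We first show that, for $z$ supported on $M$ words, the derivative of $z(U)$ in any unit direction has norm $O(R\Lambda_M^2)$.

Fix a position in the words and the letter at that position. The corresponding part of the derivative is $\pm i\sum_{u,v}\zeta_{uv}\,uHv$. Here $|H|_2\le1$, the length of $u$ is fixed, and $u$ and $v$ each range over at most $M$ words. For unit vectors $\eta,\eta'$, the matrices with columns $(v\eta)_v$ and $(u^*\eta')_u$ have norm at most $\Lambda_M$. So the matrix $(\langle u^*\eta',Hv\eta\rangle)_{u,v}$ has Hilbert–Schmidt norm at most $\Lambda_M^2$. The claim follows from the Cauchy–Schwarz inequality. It implies that the local Lipschitz constant of $\Lambda_M$ is also $O(R\Lambda_M^2)$.

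We have $\Lambda_1=1$ and $\Lambda_{2M}\le\sqrt2\,\Lambda_M$. For $M\le Q$ and $z$ supported on $2M$ words, set
$$F_z(U)=\min\big(1,(2-\ell^{-5}\Lambda_M(U))_+\big)\,\|z(U)\| .$$
On its support $\Lambda_{2M}\le3\ell^5$, so $F_z$ is $O(R\ell^{10})$-Lipschitz. Lemma 7 and (2) give $\mathbb P(F_z\ge\ell^5/2)\le2\exp(-cn\ell^{-14})$.

For each possible support, take a $\frac12$-net of the unit ball of coefficients. This gives $e^{O(QR)}$ elements $z$ in total. If $\Lambda_M\le\ell^5<\Lambda_{2M}$, then $F_z\ge\ell^5/2$ for one of them. A union bound over the net and over $M=1,2,4,\dots$ completes the proof. ∎

**Corollary 8.** *Let $1\ne y\in\mathbb B_{4R}$.*

*(i) If $U$ is good, then $|\operatorname{Tr}y(U)|\le n^{2/3}$.*

*(ii) If $f\in\mathcal H_{16E}$, then $\|(\operatorname{Tr}y)f\|\le n\ell^{-900}\|f\|$.*

*Proof.* The centralizer of $y$ is cyclic, so each of its cosets meets $\mathbb B_R$ in $O(R)$ points. Hence $y$ has $Q$ distinct conjugates in $\mathbb B_{6R}$. Their average has the same trace as $y(U)$, and has norm at most $\ell^5/\sqrt Q$. This proves (i).

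The function $F=|\operatorname{Tr}y|/n$ is $O(R/\sqrt n)$-Lipschitz, and $\mathbf EF\le2n^{-1/3}$ by (i) and Proposition 6. If $\|f\|=1$, then (1) gives $\operatorname{Ent}(|f|^2)=O(E/n)$. Combining the inequality $\mathbf E[\Phi|f|^2]\le\operatorname{Ent}(|f|^2)+\ln\mathbf Ee^\Phi$ with (2), we get
$$\mathbf E\big[(F-\mathbf EF)^2|f|^2\big]=O(R^2E/n^3)=O(\ell^{-1900}).$$
This proves (ii). ∎

## 5 Counting with non-commuting projections

In this section $U$ is fixed and the operators act on $\mathcal V$. We show that a vector can be exceptional for only a few members of a large family of observables.

### 5.1 Sums of positive contractions

**Lemma 9.** *Let $F_1,\dots,F_M$ be positive contractions. Suppose that every product of $p$ of them with distinct indices has norm at most $M^{-p}$. Then $\sum_jF_j\le2p^2$.*

*Proof.* Let $t=\|\sum_jF_j\|$. For a partition $\tau$ of $\{1,\dots,p\}$ with $|\tau|$ blocks, let $\Phi(\tau)$ be the sum of $F_{j_1}\cdots F_{j_p}$ over the indices that are constant on each block.

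We claim that $\|\Phi(\tau)\|\le t^{|\tau|}$. A singleton contributes the factor $\sum_jF_j$. Give each larger block its own tensor factor $\mathbb C^M$ to store the index. Its first position becomes the row $(F_j)_j$, its last position the column $(F_j)_j$, and the others diagonal contractions. The row and the column have norm $\|\sum_jF_j^2\|^{1/2}\le\sqrt t$, which proves the claim.

By Möbius inversion, the sum over distinct indices equals $\sum_\tau\mu(\tau)\Phi(\tau)$, where $\sum_\tau|\mu(\tau)|t^{|\tau|}=t(t+1)\cdots(t+p-1)$. This sum has norm at most $1$. Isolating the partition into singletons gives
$$t^p\le1+t(t+1)\cdots(t+p-1)-t^p.$$
If $t\ge2p^2$, the right-hand side is at most $1+(e^{1/4}-1)t^p<t^p$, a contradiction. ∎

### 5.2 One-body observables

**Proposition 10.** *Let $(M_x)_{x\in\mathbb B_R}$ be Hermitian $n\times n$ matrices such that $\|\sum_x\zeta_xM_x\|\le\Gamma|\zeta|_2$ for every complex vector $\zeta$ with at most $q$ nonzero entries. If $T\ge\ell^{10}\Gamma\sqrt q>0$, then*
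$$\sum_{x\in\mathbb B_R}\mathbf 1\{|d\pi(M_x)|>T\}\le4q^2 .$$

*Proof.* Let $m=\ell^3$ and
$$\phi(t)=\Big(1-\Big(\frac{\sin(2t/T)}{2t/T}\Big)^{2\ell}\Big)^m .$$
On the real line $0\le\phi\le1$, and $\phi\ge1/2$ outside $[-T,T]$. The function $\phi$ vanishes to order $2m$ at $0$. It is the Fourier transform of a measure of total variation at most $2^m$ supported in $[-4\ell^4/T,4\ell^4/T]$.

For distinct $x_1,\dots,x_q$, consider the entire function $\Psi(z)=\prod_{j=1}^q\phi(z\,d\pi(M_{x_j}))$. For $|z|=4$, it is an integral of operators $\pi(G)$ against a measure of total variation at most $2^{mq}$, where
$$G=\prod_{j=1}^qe^{\zeta_jM_{x_j}},\qquad|\zeta_j|\,\Gamma\le\delta:=16\ell^{-6}q^{-1/2}.$$
Here $\pi$ is extended holomorphically: $\pi(G)=G^{\otimes q_+}\otimes((G^{-1})^{\mathsf T})^{\otimes q_-}$.

For an interval $I$ of indices, write the partial product as $1+\Sigma_I+\Sigma_I'$, with $\Sigma_I=\sum_{j\in I}\zeta_jM_{x_j}$. By hypothesis $\|\Sigma_I\|\le\delta\sqrt{|I|}$. We claim that $\|\Sigma_I'\|\le4\delta^22^h(h+1)$ whenever $|I|\le2^h\le2q$. This is clear for $h=0$. If $I$ is split into two intervals of length at most $2^{h-1}$, then
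$$\Sigma_I'=\Sigma_1'+\Sigma_2'+(\Sigma_1+\Sigma_1')(\Sigma_2+\Sigma_2').$$
By induction each bracket has norm at most $2\delta2^{(h-1)/2}$, since $\delta\sqrt q\,\ell=o(1)$. The claim follows.

Hence $\|G-1\|\le1/2$ and $\|\pi(G)\|\le2^q$. Since $\Psi$ vanishes to order $2mq$ at $0$, the Schwarz lemma gives
$$\|\Psi(1)\|\le4^{-2mq}\,2^{mq}\,2^q\le|\mathbb B_R|^{-q}.$$
We conclude by Lemma 9 with $p=q$. ∎

### 5.3 Pair observables

Mixed tensors give rise to a second family of observables. Define
$$N_y=-\sum_aJ_a^+\,d\pi^-(yH_ay^*)=\pi^-(y)N_1\pi^-(y)^*=n\sum_{i\le q_+}\sum_{j\le q_-}\Xi_y^{ij}.$$
Here $\Xi_y^{ij}$ is the projection onto the unit vector $n^{-1/2}\sum_be_b\otimes\bar ye_b$ in the $i$-th standard and $j$-th conjugate factors. We have $\pi(x)^*N_y\pi(x)=N_{x^{-1}yx}$, and
$$\|\Xi_y^{ij}\Xi_{y'}^{ij}\|=|\operatorname{Tr}(y^{-1}y')|/n,\qquad\|\Xi_y^{ij}\Xi_{y'}^{ij'}\|=1/n\quad(j\ne j').$$
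Any family of projections satisfies $\|\sum_\alpha\Xi_\alpha\|\le\max_\alpha\sum_\beta\|\Xi_\alpha\Xi_\beta\|$. Applying this for each fixed $i$ shows that $0\le N_y\le2nq$ for every $U$. For good $U$, it also shows, with Corollary 8(i), that
$$\sum_{y\in S}N_y\le2nq\qquad\text{whenever }S\subset\mathbb B_{2R},\ |S|\le\ell^{11}. \tag{8}$$

We say that an operator $Y$ *moves* a self-adjoint operator $A$ by at most $b$ if $\mathbf 1\{A=t'\}Y\mathbf 1\{A=t\}=0$ whenever $|t-t'|>b$. Such bounds add under products.

Under conjugation by $\pi$, the operators $J_a^\pm$ transform in the adjoint representation. By (5), they change highest weights by at most $2$ in $\ell^1$ norm. They also commute with the Casimir operators $\mathcal C^\pm$ of $\pi^\pm$. Since $2N_1=\mathcal C^++\mathcal C^--\mathcal C$, we deduce from (4), after conjugating by $\pi^-(y)$, that
$$\text{each }J_a^\pm\text{ moves each }N_y\text{ by at most }2n. \tag{9}$$

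Set $\kappa=nq\ell^{-10}$. Let $\mathcal U(x)$ consist of the nontrivial prefixes of $x$ and their inverses.

**Proposition 11.** *If $q\ge\ell^{500}$ and $U$ is good, then*
$$\sum_{x\in\mathbb B_R}\ \sum_{u\in\mathcal U(x)}\pi(x)^*\mathbf 1\{N_u\ge\kappa\}\pi(x)\le\ell^{27}.$$

*Proof.* By (3), there is a polynomial $h:[0,2nq]\to[0,1]$ of degree at most $\ell^{50}$ with $h\ge1/2$ on $[\kappa,2nq]$ and $h\le\delta:=e^{-\ell^{29}}$ on $[0,\kappa/2]$. Let $p=\ell^{11}$, and let $Y=h(N_{y_1})\cdots h(N_{y_p})$ with distinct $y_j\in\mathbb B_{2R}$.

By (9), the product of the first $j-1$ factors moves $N_{y_j}$ by at most $4n\ell^{61}\le\kappa/4$. Hence $\|\mathbf 1\{N_{y_j}\le\kappa/4\}Y\|\le\delta$. For a unit vector $\eta$, (8) gives
$$\frac{p\kappa}4\big(\|Y\eta\|^2-\delta^2\big)\le\sum_j\langle Y\eta,N_{y_j}Y\eta\rangle\le2nq\|Y\eta\|^2 .$$
Thus $\|Y\|\le2\delta\le|\mathbb B_{2R}|^{-p}$, and Lemma 9 yields $\sum_{y\in\mathbb B_{2R}}\mathbf 1\{N_y\ge\kappa\}\le4\ell^{22}$.

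It remains to check that each $y$ equals $x^{-1}ux$ for at most $2R^2$ pairs $(x,u)$. Up to replacing $y$ by $y^{-1}$, we may assume that $x=uv$ without cancellation, with $u\neq1$. Then $y=v^{-1}uv\in\mathbb B_{2R}$. We show that $y$, $|u|$ and $|v|$ determine $v$, and hence $u$.

Write $v=v'w$ and $y=w^{-1}y'$, where $w$ is the part that cancels in $vy=uv$. Then $|y|=|u|+2|w|$, which determines $w$, $y'$ and $|v'|$. As strings, $v'y'=uv'w$. Hence $v'y''=uv'$, where $y''$ consists of the first $|u|$ letters of $y'$. Iterating this identity shows that $v'$ is a suffix of a long repetition of $y''$. It is therefore determined by its length. ∎

## 6 Joint measurement of position and momentum

This section compares the translates of $D_s$ with one-body observables of the kind treated in Proposition 10. We assume that $\ell^{500}\le q\le Q$. We fix a generator $s=g_i$ and write $L=L_s$. Set
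$$\sigma=\ell^{100}q^{-1/2}\le\ell^{-150},\qquad T=nq/(4\ell).$$

### 6.1 The classical momentum

Let $\xi=(\xi_a)_{a\le n^2}$ be a standard Gaussian vector with law $\gamma$, and let $X=\sigma n^{-1/2}\sum_a\xi_aH_a$. We view $\mathcal H$ as the subspace of $\mathcal H\otimes L^2(\gamma)$ of functions that do not depend on $\xi$.

On $L^2(\gamma)$ we have $\xi_a=\partial_a+\partial_a^*$. Put $p_a=(\partial_a-\partial_a^*)/(2i)$. The number operator $\mathcal N=\sum_a\partial_a^*\partial_a$ gives the Hermite degree, and the unitary $\mathcal F=(-i)^{\mathcal N}$ satisfies $\mathcal Fp_a\mathcal F^*=\xi_a/2$.

Define $\hat U$ by $\hat U_s=e^{-iX}U_s$, leaving the other generators unchanged. The change of variables $(\mathcal WF)(\hat U,\xi)=F(U,\xi)$ is unitary. For $x\in\mathbb B_R$, let $\hat B_x$ be the self-adjoint operator that $\mathcal F\mathcal W$ transforms into multiplication by
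$$d\pi(M_x),\qquad M_x=\frac{\sqrt n}{2\sigma}\,x(\hat U)^*\Big(\sum_a\xi_aH_a\Big)x(\hat U). \tag{10}$$
Polynomials in $(U,\xi)$ lie in its domain. On them, the chain rule gives
$$\hat B_x=\sum_ad\pi\big(x(\hat U)^*H_ax(\hat U)\big)\Big(\int_0^1L(e^{i\tau X}H_ae^{-i\tau X})\,d\tau+\frac{\sqrt n}\sigma p_a\Big). \tag{11}$$

For any letter $t$, let $Z_t=\mathbf 1\{\operatorname{dist}(D_t,\{0,1\})>1/\ell\}$.

**Proposition 12.** *Let $f\in\mathcal H_E$ take values in $V_\rho\otimes\mathcal K$, with $\|f\|\le1$. For every $x\in\mathbb B_R$,*
$$\|Z_s\Pi(x)f\|\le\|\mathbf 1\{|\hat B_x|>T\}f\|+\sum_{u\in\mathcal U(x)}\|\mathbf 1\{N_u\ge\kappa\}\Pi(x)f\|+2e^{-\ell^3}.$$

The last term is small enough to be summed over $\mathbb B_R$. We first prove a norm comparison with a much larger error, and then iterate it.

### 6.2 A norm comparison

Fix $x$, and set $B=\Pi(x)\hat B_x\Pi(x)^*$. Let $A=A_s-\mathcal C$ if $x$ begins with $s$, and $A=A_s$ otherwise. Let $\mathcal L$ be the space of $\mathcal H_{16E}$-valued polynomials in $\xi$ of degree at most $\ell^8$.

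The *elementary operators* are the $J_a^\pm$, the $L_a$, and the multiplications by entries of the $U_j$ and $\bar U_j$. An operator has *order* at most $m$ if it is a polynomial of degree at most $m$ in the elementary operators, whose coefficients are polynomials in the $\xi_a$ and $p_a$.

**Lemma 13.** *There is an operator $B^\circ$ of order at most $\ell^7$, which raises the degree in $\xi$ by at most $\ell^4+1$, such that for all $F\in\mathcal L$,*
$$\|(B-B^\circ)F\|\le e^{-\ell^4}\|F\|,\qquad\|(B^\circ-A)F\|\le nq\ell^{-90}\|F\|+\sum_{u\in\mathcal U(x)}\|N_uF\| .$$

*Proof.* **Step 1: expansion.** Index the occurrences of $s^{\pm1}$ in $x$ by $j$, and let $\epsilon_j=\pm1$ be the exponent. Let $u_j$ be the prefix preceding the occurrence if $\epsilon_j=1$, and the prefix ending with it if $\epsilon_j=-1$. These prefixes are distinct. One of them is trivial exactly when $x$ begins with $s$. By the Leibniz rule,
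$$\tilde L_a:=\Pi(x)L_a\Pi(x)^*=L_a-\sum_j\epsilon_j\,d\pi(u_jH_au_j^*).$$

The matrix $G=x(U)x(\hat U)^*$ is a product of at most $R$ factors $\exp(\pm iu_jXu_j^*)$. Put $G_\tau=Ge^{-i\tau X}$. After a change of orthonormal basis, (11) gives $B=B'+B''$, where
$$B'=\int_0^1\sum_ad\pi(G_\tau H_aG_\tau^*)\tilde L_a\,d\tau,\qquad B''=\frac{\sqrt n}\sigma\sum_ad\pi(GH_aG^*)p_a .$$
Expand the exponentials, and let $B_h'$ and $B_h''$ be the terms of degree $h$ in $X$. In these terms, the argument of $d\pi$ is a combination of matrices $\alpha H_a\beta$, where $\alpha$ and $\beta$ are products of $h$ factors $uXu^*$ in total, with $u\in\mathbb B_R$. The absolute values of the coefficients sum to at most $(4R)^h/h!$. We define $B^\circ=\sum_{h\le\ell^4}(B_h'+B_h'')$. It has the stated order and degree.

**Step 2: Gaussian estimates.** Let $F$ be a Hilbert-valued polynomial of degree at most $m$ in $\xi$. Hypercontractivity [14] and the definition of $\mathcal N$ give
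$$\|F\|_{L^b}\le(b-1)^{m/2}\|F\|\quad(b\ge2),\qquad\sum_a\|\partial_aF\|^2\le m\|F\|^2. \tag{12}$$
The standard bound on the norm of a GUE matrix gives $(\mathbf E\|X\|^b)^{1/b}=O(\sigma\sqrt b)$. We apply Hölder's inequality with exponents $4m+2$ and $2+1/m$. For $m\le2\ell^8$ and a universal $c_1\ge1$, this yields
$$\big\|\,\|X\|^hF\big\|\le\omega_h\|F\|,\qquad\omega_h=(c_1\sigma\ell^4\sqrt h)^h,\qquad\frac{(4R)^h}{h!}\omega_h\le(\sigma\ell^7)^h. \tag{13}$$

Next, let $Y_a$ and $Y_{ab}$ be operators on $\mathcal H$, and suppose that each family has norm at most $v$ both as a single row and as a single column. The second bound in (12), the Cauchy–Schwarz inequality and duality give the following norm bounds on polynomials of degree at most $m$:

- $v\sqrt{m+1}$ for $\sum Y_ap_a$;
- $v(m+2)$ for $\sum Y_{ab}\partial_a\partial_b$ and for $\sum Y_{ab}\partial_a^*\partial_b^*$;
- $m$ times the norm of the block matrix $(Y_{ab})$ for $\sum Y_{ab}\partial_a^*\partial_b$.

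All norms below are taken on $\mathcal L$. Bounding the $n^2$ summands separately with (13) gives $\|B_h'\|+\|B_h''\|\le n^{O(1)}(\sigma\ell^7)^h$. Summing over $h>\ell^4$ proves the first inequality of the lemma.

**Step 3: the main term.** We have $B_0'=A-\sum_{u_j\ne1}\epsilon_jK_{u_j}$, where $K_u=\sum_aJ_a\,d\pi(uH_au^*)$. Expand $K_u$ over ordered pairs of tensor factors. Pairs of opposite type give $-N_u-N_{u^{-1}}$. Two distinct factors of the same type give a unitary. A repeated factor gives an operator of norm $|\operatorname{Tr}u|$. By Corollary 8(ii),
$$\|K_u+N_u+N_{u^{-1}}\|\le q^2+nq\ell^{-900}.$$
It now suffices to show that the other terms of $B^\circ$ have total norm $O(nq\ell^{-96})$.

**Step 4: the terms $B_h'$ for $1\le h\le\ell^4$.** The map $H\mapsto\alpha H\beta$ has norm at most $\|X\|^h$ for the Hilbert–Schmidt norm. Since $\mathcal C\le2nq$, the Cauchy–Schwarz inequality gives, pointwise,
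$$\Big\|\sum_ad\pi(\alpha H_a\beta)\,d\pi(uH_au^*)\Big\|\le2nq\|X\|^h .$$
For the part containing $L_a$, consider a single standard tensor factor. On that factor,
$$\sum_a\alpha H_a\beta\,L_aF=\alpha\Big(\sum_aH_aL_a\Big)(\beta F)-\alpha\sum_aH_a(L_a\beta)F. \tag{14}$$
By Lemma 4(iv), $\sum_aH_aL_a$ has norm at most $n+4\sqrt E+2Rh$ on the components of $\beta F$. The derivative $L_a\beta$ is a sum of at most $2Rh$ terms $\pm\beta'H_a\beta''$ with $\beta=\beta'\beta''$, and $\sum_aH_a\beta'H_a\beta''=\operatorname{Tr}(\beta')\beta''$. So (14) has norm $O(\sqrt E+nRh)\,\omega_h\|F\|$.

On a conjugate factor, $d\pi(\alpha H_a\beta)$ acts as $-\beta^{\mathsf T}H_a^{\mathsf T}\alpha^{\mathsf T}$, and the same argument applies. Summing over the $q$ factors and using (13),
$$\sum_{1\le h\le\ell^4}\|B_h'\|=O\big(\sigma\ell^{13}(q\sqrt E+nq)\big)\le nq\ell^{-100}.$$
The last inequality is the main use of the upper bound on $Q$: we have $\sigma q\sqrt E\le nq\,\ell^{104}\sqrt{Q/n}$.

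**Step 5: the terms $B_h''$.** For $h=0$, Step 2 gives
$$\|B_0''\|=O\big(\sigma^{-1}\sqrt n\,\sqrt{nq}\,\ell^4\big)=O(nq\ell^{-96}).$$

For $2\le h\le\ell^4$, we use the analogue of (14) for $p_a$, in which $L_a\beta$ is replaced by $[p_a,\beta]=-i\partial_a\beta$. The operator $\sum_aH_ap_a$ contributes $O(\sqrt n\,\ell^4)$. The matrix $\sum_aH_a\partial_a\beta$ is a sum of at most $h$ terms $\sigma n^{-1/2}\operatorname{Tr}(\beta')\beta''$, with $\beta=\beta'X\beta''$. Each tensor factor therefore contributes $O(\sqrt n\,\ell^4\omega_h)$, and
$$\sum_{2\le h\le\ell^4}\|B_h''\|=O\big(nq\,\sigma^{-1}\ell^4(\sigma\ell^7)^2\big)\le nq\ell^{-100}.$$

Finally, $B_1''$ is a sum of at most $R$ terms $\pm i\sum_{a,b}Y_{ab}\,\xi_bp_a$, with $Y_{ab}=d\pi([uH_bu^*,H_a])$. We have
$$2i\,\xi_bp_a=\partial_b\partial_a+\partial_b^*\partial_a-\partial_a^*\partial_b-\partial_b^*\partial_a^*-\delta_{ab}.$$
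The constant term gives $\sum_aY_{aa}=d\pi(\operatorname{Tr}(u^*)u-\operatorname{Tr}(u)u^*)$. This vanishes if $u=1$. Otherwise it has norm at most $2nq\ell^{-900}$, by Corollary 8(ii).

Conjugation by $u$ is an orthogonal change of the index $b$, so we may compute the norms required by Step 2 with $u=1$. Since $\sum_a|[H_a,H]|_2^2\le2n|H|_2^2$, the row and column norms are at most $\sqrt{2n\cdot2nq}$. The block matrix $(Y_{ab})=-(Y_{ba})$ equals $\sum_cJ_c\otimes\operatorname{ad}(H_c)$. As in (6), this is half a difference of Casimir operators, so it has norm $O(n)$ by (4) and (5). Hence
$$\|B_1''\|=O\big(R(n\sqrt q\,\ell^8+nq\ell^{-900})\big)\le nq\ell^{-100}.$$
This completes the proof. ∎

### 6.3 From norms to spectral projections

**Lemma 14.** *Let $Y$ have order at most $m\le\ell^{60}$. Then $Y$ raises $\sqrt\Delta$ by at most $m\sqrt n$, and moves each $N_u$ by at most $2nm$. Its restriction to $\mathcal H_{4E}$ moves $A$ by at most $nq\ell^{-100}$.*

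*Proof.* The first assertion follows from Section 3.1. For the second, conjugate an elementary operator by multiplication by $\pi^-(u(U))$. The result is a sum of terms, each of which acts on $\mathcal V$ as $1$ or as some $J_a^\pm$. We conclude by applying (9) to $N_1$.

For the third, (6) expresses $A$ through the commuting Casimir operators of the three actions generated by $J$, $-L$ and $J-L$. Under each action, the elementary operators transform in sums of trivial, standard, conjugate and adjoint representations. By (5), each changes the highest weights by at most $2$ in $\ell^1$ norm. All the highest weights that occur have entries bounded by $4\sqrt E+q$. By (4), $Y$ moves $A$ by $O(m(\sqrt E+n))\le nq\ell^{-100}$. ∎

*Proof of Proposition 12.* By (3), there is a polynomial $\theta:[0,2nq]\to[0,1]$ of degree at most $\ell^{50}$ with $1-\theta\le e^{-\ell^{29}}$ on $[0,\kappa]$ and $\theta\le e^{-\ell^{29}}$ on $[2\kappa,2nq]$. Let $\Theta=\prod_{u\in\mathcal U(x)}\theta(N_u)$, with the factors arranged arbitrarily. This is a contraction of order at most $\ell^{55}$.

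The space $\mathcal H_{4E}$ is invariant under $A$. Define operators with this domain by
$$Y_0=\Theta^*,\qquad Y_{j+1}=B^\circ Y_j-Y_jA\qquad(j<\ell^3).$$
They have order at most $\ell^{56}$, and their ranges lie in $\mathcal L$.

We first claim that
$$\|\mathbf 1\{N_u>3\kappa\}Y_j\|\le e^{-\ell^{28}}\qquad(u\in\mathcal U(x)). \tag{15}$$
Indeed, $Y_j$ is a signed sum of $2^j$ terms $(B^\circ)^{k}\Theta_1\theta(N_u)\Theta_2A^{j-k}$, where $\Theta^*=\Theta_1\theta(N_u)\Theta_2$. By Lemma 14, $(B^\circ)^k\Theta_1$ moves $N_u$ by at most $\kappa$. So in (15) we may replace $\theta(N_u)$ by $\mathbf 1\{N_u>2\kappa\}\theta(N_u)$, which has norm at most $e^{-\ell^{29}}$. The inserted projection is the conjugate of a constant operator by $\pi^-(u(U))$, so it raises $\sqrt\Delta$ by at most $2R\sqrt{2nq}=o(\sqrt E)$. All intermediate vectors thus remain in $\mathcal L$, where $A$ and $B^\circ$ have norm at most $n^3$. Since $(2n^3)^{j}=e^{O(\ell^4)}$, this proves (15).

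Now write $Y_{j+1}=(B^\circ-A)Y_j+[A,Y_j]$. By Lemma 13 and (15), the first term has norm at most
$$(nq\ell^{-90}+6R\kappa)\|Y_j\|+1\le\tfrac T8\|Y_j\|+1 .$$
By Lemma 14, the function $t\mapsto e^{itA}Y_je^{-itA}$ has exponential type at most $T/8$. Its norm on the real line is $\|Y_j\|$, so Bernstein's inequality gives $\|[A,Y_j]\|\le\frac T8\|Y_j\|$. By induction,
$$\|Y_j\|\le(T/3)^j .$$

For an operator $Y$, write $\langle Y\rangle=\mathbf 1\{|B|\le T\}\,Y\,\mathbf 1\{|A|\ge2T\}$. We have $\langle Y\rangle A=B\langle Y\rangle-\langle BY-YA\rangle$. Inverting $A$ on $\{|A|\ge2T\}$ gives
$$\|\langle Y\rangle\|\le\tfrac12\|\langle Y\rangle\|+\tfrac1{2T}\|\langle BY-YA\rangle\| .$$
With the first bound of Lemma 13, this yields
$$\|\langle Y_j\rangle\|\le T^{-1}\big(\|\langle Y_{j+1}\rangle\|+e^{-\ell^4}\|Y_j\|\big).$$
Iterating $\ell^3$ times, we get $\|\langle\Theta^*\rangle\|\le3^{-\ell^3}+e^{-\ell^4}\le e^{-\ell^3}$.

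Let $F=\Pi(x)f$ and $F'=\mathbf 1\{|A|\ge2T\}F$. Both belong to $\mathcal H_{4E}$, and
$$\|F'\|^2=\langle F',(1-\Theta)F\rangle+\langle\Theta^*F',F\rangle\le\|F'\|\Big(\|(1-\Theta)F\|+\|\mathbf 1\{|B|>T\}F\|+e^{-\ell^3}\Big).$$
A telescoping sum gives $\|(1-\Theta)F\|\le\sum_u\|\mathbf 1\{N_u\ge\kappa\}F\|+e^{-\ell^3}$. By the definition of $B$, we have $\|\mathbf 1\{|B|>T\}F\|=\|\mathbf 1\{|\hat B_x|>T\}f\|$. Finally, on $V_\rho\otimes\mathcal K$-valued functions $A$ equals $CD_s$ or $C(D_s-1)$, and $2T\le C/\ell$. Hence $\|Z_sF\|\le\|F'\|$. ∎

## 7 Delocalization of outliers

We now combine the previous sections and prove Theorem 1.

### 7.1 Main technical statement

**Theorem 15.** *Let $1\le|\rho|\le Q$, and let $f$ be a $V_\rho\otimes\mathcal K$-valued function such that*
$$\|f\|\le1,\qquad\sup_U|f(U)|\le e^{Q\ell^3},\qquad\|\mathbf 1\{\Delta>E\}f\|\le e^{-\ell^4}.$$
*Set $f^\circ=\mathbf 1\{\Delta\le E\}f$. Then, for every letter $s$,*
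$$\sum_{x\in\mathbb B_{R-1}}\|\mathbf 1\{D_s<-1/\ell\}\Pi(x)f^\circ\|^2\le n^2 .$$

### 7.2 Proof of Theorem 15

If $q<\ell^{500}$, Lemma 4(iii) gives $D_s\ge-O(\sqrt E/n)\ge-1/\ell$ on $\mathcal H_{4E}$, so the sum vanishes.

Suppose that $q\ge\ell^{500}$. By Lemma 4(i), $Z_{s^{-1}}=\Pi(s)^*Z_s\Pi(s)$. It is therefore enough to bound $\sum_{x\in\mathbb B_R}\|Z_s\Pi(x)f^\circ\|^2$ for $s=g_i$. We apply Proposition 12 to $f^\circ$, and then replace $f^\circ$ by $f$ at a cost $e^{O(\ell^2)-\ell^4}$. The sum is at most
$$3\sum_{x\in\mathbb B_R}\|\mathbf 1\{|\hat B_x|>T\}f\|^2+6R\sum_{x\in\mathbb B_R}\sum_{u\in\mathcal U(x)}\|\mathbf 1\{N_u\ge\kappa\}\Pi(x)f\|^2+o(1). \tag{16}$$
By Proposition 6 and the bound on $\sup|f|$, the mass of $|f|^2$ on tuples that are not good is at most $\exp(2Q\ell^3-n\ell^{-15})\le e^{-\ell^4}$. By Proposition 11, the second term of (16) is then $O(\ell^{29})$.

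For the first term, let $F=\mathcal F\mathcal Wf$. Call $(\hat U,\xi)$ *regular* if $\hat U$ is good and the matrices $M_x$ in (10) satisfy the hypothesis of Proposition 10 with $\Gamma=n\ell^6/\sigma$. Since $\ell^{10}\Gamma\sqrt q=nq\ell^{-84}\le T$, the regular points contribute at most $12q^2$ to (16). It remains to show that $|F|^2$ has mass $O(e^{-\ell^4})$ on the irregular points.

The operator $\mathcal F$ is unitary for each fixed $\hat U$. So the mass of $|F|^2$ on the set where $\hat U$ is not good is again at most $e^{-\ell^4}$.

Fix a good $\hat U$. Let $\eta,\eta'$ be unit vectors, and let $\zeta$ be a unit vector with at most $q$ nonzero entries. Then
$$\Big\langle\eta',\sum_x\zeta_xM_x\eta\Big\rangle=\frac{\sqrt n}{2\sigma}\sum_a\xi_a\operatorname{Tr}(H_aY),\qquad Y=\sum_x\zeta_x\,(x(\hat U)\eta)(x(\hat U)\eta')^* .$$
The matrix whose columns are the $x(\hat U)\eta$, for $x$ in the support of $\zeta$, has norm at most $\ell^5$. Hence $|Y|_2\le\ell^5$, and this Gaussian variable exceeds $\Gamma/2$ in modulus with probability at most $e^{-cn\ell^2}$. The triples $(\eta,\eta',\zeta)$ admit a $\frac1{10}$-net, taken support by support, of size $e^{O(n+qR)}=e^{O(n)}$. The set of irregular $\xi$ therefore has measure at most $e^{-10n}$. By the Cauchy–Schwarz inequality and (12) with $b=4$, the function $\mathbf 1\{\mathcal N\le n\}F$ has mass at most $3^ne^{-5n}$ on these points.

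Finally, we bound $\|\mathbf 1\{\mathcal N>n\}F\|=\|\mathbf 1\{\mathcal N>n\}\mathcal Wf\|$. As an $\mathcal H$-valued function of $\xi$, we have $\mathcal Wf^\circ=e^{iL(X)}f^\circ$. By Duhamel's formula, $\partial_{a_1}\cdots\partial_{a_j}\mathcal Wf^\circ$ is $(i\sigma/\sqrt n)^j$ times an average of vectors
$$e^{it_0L(X)}L_{a_{\tau(1)}}e^{it_1L(X)}\cdots L_{a_{\tau(j)}}e^{it_jL(X)}f^\circ,$$
over permutations $\tau$ and points $t$ of the simplex. All these operators preserve $\mathcal H_E$, on which $\sum_aL_a^2\le E$. Therefore
$$\big\langle\mathcal Wf^\circ,\mathcal N(\mathcal N-1)\cdots(\mathcal N-j+1)\mathcal Wf^\circ\big\rangle=\sum_{a_1,\dots,a_j}\|\partial_{a_1}\cdots\partial_{a_j}\mathcal Wf^\circ\|^2\le\Big(\frac{\sigma^2E}n\Big)^j=(Q\ell^{207})^j .$$
Markov's inequality with $j=\ell^4$ gives $\|\mathbf 1\{\mathcal N>n\}\mathcal Wf^\circ\|\le e^{-\ell^4}$. Since $\|f-f^\circ\|\le e^{-\ell^4}$, the irregular points have mass $O(e^{-\ell^4})$, as required.

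Thus (16) is at most $12q^2+O(\ell^{29})\le n^2$. ∎

### 7.3 Proof of Theorem 1

Let $P$ be self-adjoint, and put $m=\|P_\star\|$ and $K=\sum_w\|a_w\|$. We claim that, for $n$ large and all $1\le|\rho|\le Q$,
$$\mathbb P\big(P_\rho\text{ has an eigenvalue larger than }m+3\varepsilon\big)\le e^{-2Q}. \tag{17}$$
Suppose that this fails along a sequence of pairs $(n,\rho)$. In particular, $m+3\varepsilon\le K$.

**Step 1: a function of small energy carried by the outliers.** Let $\beta=Q\ell^2$, and define the equivariant function
$$f_0=e^{\beta P_\rho}\big/\big(\mathbf E\operatorname{Tr}e^{2\beta P_\rho}\big)^{1/2}.$$
By assumption $\mathbf E\operatorname{Tr}e^{2\beta P_\rho}\ge e^{-2Q+2\beta(m+3\varepsilon)}$, while the size of $P_\rho$ is at most $re^{Q\ell}$. Hence
$$\|f_0\|=1,\qquad\sup|f_0|\le e^{Q\ell^3},\qquad\|\mathbf 1\{\Pi(P)\le m+2\varepsilon\}f_0\|\to0. \tag{18}$$

Let $\partial$ be one of the real vector fields $iL_{s,a}$. By Jensen's inequality,
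$$\Big(\frac{e^{\beta t}-e^{\beta t'}}{t-t'}\Big)^2\le\frac\beta2\,\frac{e^{2\beta t}-e^{2\beta t'}}{t-t'} .$$
We apply this in an eigenbasis of $P_\rho$ and integrate by parts:
$$\mathbf E\,|\partial e^{\beta P_\rho}|_2^2\le\frac\beta2\,\mathbf E\operatorname{Tr}\big(\partial(e^{2\beta P_\rho})\,\partial P_\rho\big)=-\frac\beta2\,\mathbf E\operatorname{Tr}\big(e^{2\beta P_\rho}\,\partial^2P_\rho\big).$$
The Laplacian of $\pi_\rho(w(U))$ is a signed sum of at most $|w|^2$ terms $\sum_aW_1J_aW_2J_aW_3$, with $W_1,W_2,W_3$ unitary. Each has norm at most $C$. It follows that $\langle f_0,\Delta f_0\rangle=O(\beta C)=O(E\ell^{-5})$.

Set $f_1=\exp(-\ell^4\Delta/E)f_0$. Then $\|f_1-f_0\|^2\le\ell^4E^{-1}\langle f_0,\Delta f_0\rangle\to0$. The heat semigroup preserves equivariance and does not increase the supremum norm. So $f_1$ satisfies the hypotheses of Theorem 15.

**Step 2: filtering.** Let $k_0\ge1$ bound the lengths of the words in $P$. By (3), there is a polynomial $h:[-K,K]\to[0,1]$ of degree at most $R/(2k_0)$ with $h\le e^{-cR}$ on $[-K,m]$ and $1-h\le e^{-cR}$ on $[m+2\varepsilon,K]$. Write $h(P)=\sum_{|w|\le R/2}b_w\otimes w$. Then
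$$\sum_w\|b_w\|^2\le\sum_w\operatorname{Tr}(b_w^*b_w)\le r\|h(P_\star)\|^2\le re^{-2cR}.$$
Let $f=\Pi(h(P))f_1^\circ$, an equivariant polynomial function. By (18), $\|f-f_0\|\to0$. Hence $\|f\|\to1$ and $\liminf\|\Pi(P)f\|\ge m+2\varepsilon$.

On the other hand, fix $x$ and $s$. The coefficients $b_w$ commute with $D_s$, so Theorem 15 and the Cauchy–Schwarz inequality give
$$\|\mathbf 1\{D_s<-1/\ell\}\Pi(x)f\|\le\sum_w\|b_w\|\,\|\mathbf 1\{D_s<-1/\ell\}\Pi(xw)f_1^\circ\|\le\sqrt r\,ne^{-cR}.$$
We have $\Pi(x)f\in\mathcal H_{4E}$, where $\|D_s\|\le n$ by Lemma 4(iii). Since $R\ge(\ln n)^2$,
$$\|(D_s)_-\Pi(x)f\|\le1/\ell+\sqrt r\,n^2e^{-cR}\to0 .$$
Proposition 5 now gives $\limsup\|\Pi(P)f\|\le m$. This contradiction proves (17).

**Step 3: conclusion.** For a general $P$, apply (17) to $\begin{pmatrix}0&P\\P^*&0\end{pmatrix}$, whose top eigenvalue in the representation $\pi_\rho$ is $\|P_\rho\|$. There are at most $(Q+1)^22^Q\le e^Q$ signatures with $|\rho|\le Q$. A union bound proves the first assertion of Theorem 1.

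By the Borel–Cantelli lemma and the density of polynomials with rational coefficients, with probability one,
$$\limsup_n\ \max_{1\le|\rho|\le q_n}\|P_\rho\|\le\|P_\star\|\qquad\text{for all }r\text{ and all }P.$$
On this event, take any sequence of pairs $(n,\rho)$ with $n\to\infty$ and $1\le|\rho|\le q_n$. The map $P\mapsto(P_\rho)$ extends to a unital $*$-homomorphism from $M_r(\mathbb C)\otimes C^*_{\mathrm{red}}(\mathbb F_d)$ to the algebra of bounded sequences of matrices modulo sequences tending to zero. Its domain is simple, by the theorem of Powers [20], so it is isometric. Thus $\limsup\|P_\rho\|=\|P_\star\|$ along every such sequence, which is the second assertion. ∎
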